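\documentclass[12pt]{amsproc}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\plim}{\operatorname*{\mathfrak{u}\text{-}lim}}

\title[The IP van der Waerden theorem beyond amenability]{The IP van
  der Waerden theorem beyond amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A group $G$ is said to have the IP van der Waerden property if, for
  every $k$ and every finite colouring of $G^k$, each IP set in $G$
  contains the step of a monochromatic triangular corner.  Nilpotent
  groups have this property and non-abelian free groups do not.
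  Bergelson and Richter asked which groups have it, and proposed
  amenability as the natural setting.

  We show that the property does not imply amenability.  Every
  Golod--Shafarevich group has an infinite quotient with Kazhdan's
  property~(T) for which the corners exist, and they can be found
  inside any prescribed piecewise syndetic set.  The proof rests on a
  uniform multiple recurrence theorem for IP-systems of
  measure-preserving transformations.  The systems need not commute;
  we only require that their quotients are again IP-systems.
\end{abstract}

\maketitle

%%%%%

\section{Introduction}

Let $G$ be a group and let $k \in \N$.  For $g \in G$ and
$(x_1,\ldots,x_k) \in G^k$, we call the configuration
\[
\{ (gx_1,\ldots,gx_j,x_{j+1},\ldots,x_k) \mid 0 \le j \le k \}
\]
a \emph{corner} with \emph{step}~$g$.  A sequence $g(1), g(2), \ldots$
in $G$ gives rise to the products
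\[
g(\alpha) = g(r_1) \cdots g(r_m), \qquad \text{where }
\alpha = \{ r_1 < \ldots < r_m \} \ne \varnothing .
\]
The map $\alpha \mapsto g(\alpha)$ is called an \emph{IP-system} and
its image an \emph{IP set}.  We say that $G$ has the \emph{IP van der
  Waerden property} if, for every~$k$, every finite colouring of $G^k$
admits a monochromatic corner whose step lies in any given IP set.

For abelian groups this is a classical theorem of Furstenberg and
Weiss~\cite{FuWe78}, and Bergelson and Leibman~\cite{BeLe03} extended
it to nilpotent groups.  In contrast, Bergelson and
Hindman~\cite{BeHi92} showed that the free group of countably infinite
rank does not have the property.  As the property passes to subgroups,
it therefore fails in every group with a non-abelian free subgroup.
In the final section of their survey~\cite{BeRi26}, Bergelson and
Richter ask for which groups the theorem remains valid.  Guided by
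work of Bergelson and McCutcheon~\cite{BeMc07}, they single out the
amenable groups as the natural class.

We show that amenability is not the dividing line, even for a stronger
property.  Recall that a subset $A$ of a group is \emph{piecewise
  syndetic} if there is a finite set $F$ such that $F^{-1}A$ contains
a right translate of every finite set.  In a finite colouring, at
least one colour class is piecewise syndetic;
see~\cite[Section~4.4]{HiSt12}.

\begin{thm} \label{thm:kazhdan} Every Golod--Shafarevich group has an
  infinite quotient $G$ with Kazhdan's property~\textup{(T)} such
  that, for every~$k$, every piecewise syndetic subset of $G^k$
  contains a corner whose step lies in any given IP set.

  In particular, there is a non-amenable $2$-generator group with the
  IP van der Waerden property.
\end{thm}

The groups in the theorem satisfy the following weak form of
amenability.  We call a group \emph{eventually amenable} if, for every
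$d \in \N$, it has a subgroup of finite index all of whose
$d$-generator subgroups are amenable.

\begin{thm} \label{thm:eventually} Let $G$ be an eventually amenable
  group, and let $A \subseteq G^k$ be piecewise syndetic.  There exists
  $M \in \N$ such that, for all $g(1), \ldots, g(M) \in G$, the set $A$
  contains a corner with step $g(\alpha)$ for some non-empty
  $\alpha \subseteq \{1,\ldots,M\}$.
\end{thm}

Since the sequence is finite, it can be reversed, so the order in
which products are formed is immaterial.  The theorem applies, in
particular, to amenable groups.  We do not know whether every group
with the IP van der Waerden property is eventually amenable; thus we
do not obtain a complete description of these groups.

In our examples, the relevant $d$-generator subgroups are finite
$p$-groups, and we have no bound for their nilpotency class.  We
therefore need a recurrence theorem whose constants do not depend on
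the acting group.  Furstenberg and Katznelson~\cite{FuKa85} proved
multiple recurrence for commuting IP-systems in abelian groups, and
Zorin-Kranich~\cite{Zo14} treated finitely generated nilpotent groups.
For corners in more general groups, recurrence along minimal
idempotents was established in~\cite{BeMc07} for $k = 2$, and
Austin~\cite{Au16} proved recurrence along F{\o}lner sequences in
amenable groups for all~$k$.  These results do not suffice for our
purpose, and we prove the following.

\begin{thm} \label{thm:recurrence} For $k \in \N$ and $\delta > 0$
  there exist $N \in \N$ and $c > 0$ with the following property.  Let
  $P_0 = \mathrm{id}, P_1, \ldots, P_k$ be IP-systems of invertible
  measure-preserving transformations of a probability space
  $(\Omega,\nu)$, indexed by the non-empty subsets of
  $\{1,\ldots,N\}$.  Suppose that
  $\alpha \mapsto P_b(\alpha) P_a(\alpha)^{-1}$ is an IP-system
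  whenever $a < b$.  Then, for every measurable set $A$ with
  $\nu(A) \ge \delta$, there exists $\alpha$ such that
  \[
  \nu \big( A \cap P_1(\alpha)^{-1}A \cap \ldots \cap
  P_k(\alpha)^{-1}A \big) \ge c .
  \]
\end{thm}

The hypothesis on the quotients is equivalent to the one-sided
condition that $P_a(r)$ commutes with $P_b(s)P_a(s)^{-1}$ for $a < b$
and $r < s$.  It cannot be omitted, by a well-known example of
Furstenberg.  Indeed, let $T$ be the Bernoulli shift on
$\{0,1\}^{\mathbb{Z}}$ and let $S$ be its conjugate by the map that
flips all coordinates but the zeroth.  Then $A = \{ x \mid x_0 = 1 \}$
satisfies $T^{-n}A \cap S^{-n}A = \varnothing$ for all $n \ge 1$.

The outline of our proof of Theorem~\ref{thm:recurrence} is due to
Austin~\cite{Au10,Au11,Au16}: one passes to a sated extension and
applies an infinitary removal lemma in the style of Tao~\cite{Ta07}.
The use of insensitive $\sigma$-algebras follows~\cite{Au11}.  The
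difficulty lies in producing enough extensions, since there is neither
a F{\o}lner sequence nor commutativity.  We work with the group defined
by the one-sided relations above and assemble the extensions along
Bass--Serre trees.  The groups in Theorem~\ref{thm:kazhdan} are
obtained by Golod's method~\cite{Go64}, combined with a theorem of
Ershov~\cite{Er11}.  Ershov and Jaikin-Zapirain~\cite{ErJa13} used
related methods to construct groups in which every finitely generated
subgroup is finite or of finite index.

\smallskip

\noindent \emph{Notation and Organisation.}  For subsets of an ordered
set, $\alpha < \beta$ means that every element of $\alpha$ precedes
every element of~$\beta$.  Functions are real-valued, and
$\sigma$-algebras are considered modulo null sets.  We write
$L^\infty(\Phi)$ for the bounded $\Phi$-measurable functions.

Section~\ref{sec:preliminaries} introduces self-similar processes.  In
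Section~\ref{sec:trees} we construct the required extensions; the key
statement is Proposition~\ref{pro:extension}.
Theorem~\ref{thm:recurrence} is proved in
Section~\ref{sec:recurrence}, and Theorems~\ref{thm:eventually}
and~\ref{thm:kazhdan} are deduced in Section~\ref{sec:groups}.

%%%%%

\section{Preliminaries} \label{sec:preliminaries}

We fix $k \in \N$.  For a countable linearly ordered set~$I$, let
$\Gamma_I$ be the group with generators $p_a(r)$, for $1 \le a \le k$
and $r \in I$, and defining relations
\[
[\, p_a(r), \, p_b(s)p_a(s)^{-1} ] = 1 \qquad \text{for $a < b$ and
  $r < s$.}
\]
We put $p_0(r) = 1$ and $d_{ab}(s) = p_b(s)p_a(s)^{-1}$.  From
$d_{ab}(s) = d_{cb}(s)d_{ca}(s)^{-1}$ we see that
\begin{equation} \label{equ:commute} p_c(r) \text{ commutes with }
  d_{ab}(s) \qquad \text{for $c \le a \le b$ and $r < s$.}
\end{equation}
By induction on $\lvert \alpha \rvert$, this gives
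$p_b(\alpha)p_a(\alpha)^{-1} = d_{ab}(\alpha)$ for $a \le b$.

We use three kinds of homomorphisms.  First, for $J \subseteq I$,
deleting generators retracts $\Gamma_I$ onto~$\Gamma_J$; so we regard
$\Gamma_J$ as a subgroup of~$\Gamma_I$.  Second, let
$(\alpha_r)_{r \in J}$ be finite non-empty subsets of an ordered set
$I'$ with $\alpha_r < \alpha_s$ for $r < s$.  Then
$p_a(r) \mapsto p_a(\alpha_r)$ defines a homomorphism
$\Gamma_J \to \Gamma_{I'}$, which we call a \emph{substitution}.
Third, for $0 \le c \le k$ there is an endomorphism $\pi_c$ of
$\Gamma_I$ given by $p_a(r) \mapsto p_{\min\{a,c\}}(r)$.

We write $\Gamma = \Gamma_\Q$ and
$\Gamma_{<r} = \Gamma_{\Q \cap (-\infty,r)}$.  For a family
$X = (X_\gamma)$ indexed by a group, the right translate $R_\delta X$
is given by $(R_\delta X)_\gamma = X_{\gamma\delta}$.  Observe that
$R_\delta R_{\delta'} = R_{\delta\delta'}$.

\begin{defn}
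  An \emph{$I$-process} is a family $X = (X_\gamma)_{\gamma \in
    \Gamma_I}$ of random variables, with values in a compact
  metrisable \emph{state space}~$K$, whose law is invariant under all
  right translations.  The common law $\mu$ of the $X_\gamma$ is its
  \emph{marginal}.  A $\Q$-process is simply called a \emph{process}.
  It is \emph{self-similar} if $(X_{\sigma(\gamma)})_{\gamma \in
    \Gamma_J}$ and $(X_\gamma)_{\gamma \in \Gamma_J}$ have the same
  law, for every finite $J \subseteq \Q$ and every substitution
  $\sigma \colon \Gamma_J \to \Gamma$.
\end{defn}

For a self-similar process, the law $\lambda$ of
$(X_{p_0(\alpha)}, \ldots, X_{p_k(\alpha)})$ does not depend
on~$\alpha$.  We write $x_0, \ldots, x_k$ for the coordinates on
$(K^{k+1},\lambda)$.  For non-empty $e \subseteq \{0,\ldots,k\}$, the
\emph{insensitive $\sigma$-algebra} $\Phi_e$ consists of the Borel
sets $B \subseteq K$ such that
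\[
1_B(x_a) = 1_B(x_b) \quad \text{$\lambda$-almost surely, for all
  $a,b \in e$.}
\]
Thus $\Phi_{\{a\}}$ is the full Borel $\sigma$-algebra, and
$\Phi_{e'} \subseteq \Phi_e$ for $e \subseteq e'$.  For
$f \in L^\infty(\Phi_e)$ we write $\widehat f = f(x_a)$, where
$a \in e$ is arbitrary; these functions generate a $\sigma$-algebra
$\widehat\Phi_e$ on $K^{k+1}$.

\begin{lemma} \label{lem:limit} For every $\N$-process $X$ there is a
  self-similar process $X^*$, with the same state space and marginal,
  such that the following hold.
  \begin{enumerate}
  \item[\textup{(i)}] If $\rho$ is continuous and $\rho(X)$ is the
    restriction to $\Gamma_\N$ of a self-similar process~$V$, then
    $\rho(X^*)$ has the same law as~$V$.
  \item[\textup{(ii)}] For bounded Borel functions $f_0, \ldots, f_k$,
    the integral $\int \prod_a f_a(x_a) \dd\lambda^*$ lies in the
    closure of the set of all numbers
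    $\E \prod_a f_a(X_{p_a(\alpha)})$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Identify finite non-empty subsets of $\N$ with positive integers via
  binary expansion, and choose an idempotent ultrafilter
  $\mathfrak{u}$ on $(\N,+)$; see~\cite{HiSt12}.  It contains
  $\{ \beta \mid \alpha < \beta \}$ for every~$\alpha$, and
  \begin{equation} \label{equ:idempotent}
    \plim_\alpha \plim_\beta \varphi(\alpha \cup \beta) = \plim_\alpha
    \varphi(\alpha)
  \end{equation}
  for every map $\varphi$ into a compact Hausdorff space.  For
  $J = \{ r_1 < \ldots < r_n \} \subseteq \Q$ define the law of
  $(X^*_\gamma)_{\gamma \in \Gamma_J}$ to be the weak limit
  \[
  \plim_{\alpha_1} \cdots \plim_{\alpha_n} \; \operatorname{Law}
  \big( (X_{\sigma(\gamma)})_{\gamma \in \Gamma_J} \big), \qquad
  \text{where } \sigma(p_a(r_i)) = p_a(\alpha_i).
  \]
  These laws are consistent and invariant under right translations,
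  hence they define a process.  It is self-similar,
  by~\eqref{equ:idempotent}.  Assertion~(i) is immediate, and so
  is~(ii) for continuous functions.  All marginals are equal to~$\mu$,
  so the general case of~(ii) follows by approximation in~$L^1(\mu)$.
\end{proof}

An \emph{extension} of a self-similar process $X$ is a self-similar
process $X'$ together with a continuous map $\rho \colon K' \to K$
such that $\rho(X')$ has the same law as~$X$.  Clearly,
$\rho^{-1}\Phi_e \subseteq \Phi'_e$.  For a family $\mathcal{E}$ of
non-empty subsets of $\{0,\ldots,k\}$ put
$\Phi_{\mathcal{E}} = \bigvee_{e \in \mathcal{E}} \Phi_e$.  Following
Austin, we call $X$ \emph{sated} if
\[
\E(f \circ \rho \mid \Phi'_{\mathcal{E}}) = \E(f \mid
\Phi_{\mathcal{E}}) \circ \rho
\]
for every extension, every family $\mathcal{E}$ and every
$f \in L^2(\mu)$.

\begin{lemma} \label{lem:sated} Every self-similar process has a sated
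  extension.
\end{lemma}

\begin{proof}
  The norm $\lVert \E(f \mid \Phi_{\mathcal{E}}) \rVert_2$ does not
  decrease under extensions and is at most $\lVert f \rVert_2$.  We
  build a tower of extensions.  In step~$n$ we consider one pair
  $(f,\mathcal{E})$ and choose an extension in which this norm is
  within $2^{-n}$ of its supremum over all extensions of the current
  process.  Here $f$ runs through a countable dense set of continuous
  functions on each of the state spaces in the tower, and each pair is
  considered infinitely often.  The inverse limit is a self-similar
  process, and no extension of it increases the norm for any of the
  pairs considered.  Two nested orthogonal projections agree on every
  vector whose images have equal norms, and the functions considered
  are dense in~$L^2$.  Hence the limit is sated.
\end{proof}

%%%%%

\section{Extensions along trees} \label{sec:trees}

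In this section we adjoin new insensitive functions to a process.  For
$0 \le l < j \le k$ we put
\[
L = \langle p_a(r) \mid a \le l, \, r \in \Q \rangle, \quad L_{<r} =
\langle p_a(s) \mid a \le l, \, s < r \rangle, \quad d(r) = d_{lj}(r).
\]
By~\eqref{equ:commute}, the element $d(r)$ centralises $L_{<r}$.

\begin{lemma} \label{lem:gluing} Let $Z$ be a process with state
  space~$K$, let $K'$ be compact metrisable, and let $z \mapsto \nu_z$
  be a probability kernel from $K^\Gamma$ to $(K')^L$.  Suppose that,
  almost surely,
  \begin{enumerate}
  \item[\textup{(i)}] $\nu_{R_\ell Z} = (R_\ell)_* \nu_Z$ for all
    $\ell \in L$, and
  \item[\textup{(ii)}] for all $r \in \Q$, the measures
    $\nu_{R_{d(r)}Z}$ and $\nu_Z$ have the same projection to
    $(K')^{L_{<r}}$.
  \end{enumerate}
  Then there is a $K'$-valued family $U = (U_\gamma)_{\gamma \in
    \Gamma}$ such that $(U,Z)$ is a process, $\nu_Z$ is the
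  conditional law of $U \vert_L$ given~$Z$, and almost surely
  \begin{equation} \label{equ:identify} U_{\ell d(r) \gamma} =
    U_{\ell\gamma} \qquad \text{for $r \in \Q$, $\ell \in L_{<r}$ and
      $\gamma \in \Gamma$.}
  \end{equation}
\end{lemma}

\begin{proof}
  Let $H$ be the group on the generators $p_a(r)$ with
  $a \in \{1,\ldots,l\} \cup \{j\}$, subject to those defining
  relations of $\Gamma$ that involve no other generators.  Fixing
  $p_a(r)$ for $a \le l$ and sending $p_a(r)$ to $p_j(r)$ for $a > l$
  defines a homomorphism $\Gamma \to H$ that is left inverse to the
  natural map $H \to \Gamma$.  Thus $H$ is a subgroup of~$\Gamma$.
  Replace the generators $p_j(r)$ by~$d(r)$.  Since
  $d_{aj}(r) = d(r)d_{al}(r)$, the relations that involve $p_j(r)$ then
  say precisely that $d(r)$ centralises~$L_{<r}$.  Hence $H$ is a
  multiple HNN extension of $L$ with stable letters~$d(r)$.

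  Consider the graph whose vertices are the cosets
  $L\gamma \subseteq \Gamma$ and which has, for each $r$ and each
  coset $L_{<r}\gamma$, an edge from $L\gamma$ to $Ld(r)\gamma$.  Its
  components correspond to the cosets of~$H$, and each is a copy of
  the Bass--Serre tree of~$H$; see~\cite[Chapter~I]{Se80}.  So the
  graph is a forest, and $\Gamma$ acts on it from the right.

  Condition on~$Z$.  For the vertex $L\gamma$ we prescribe that
  $(U_{\ell\gamma})_{\ell \in L}$ has the law $\nu_{R_\gamma Z}$.
  By~(i), this does not depend on the representative~$\gamma$.  Along
  the edge $L_{<r}\gamma$ we identify coordinates of the two adjacent
  vertices as in~\eqref{equ:identify}.  By~(ii), the two prescribed
  laws agree on the identified coordinates.  We now give $U$ the
  corresponding Markov law: distinct components are independent, and
  the two sides of each edge are conditionally independent given the
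  coordinates identified along that edge.  On a tree this law exists
  and is unique.  It is obtained by attaching one vertex at a time, by
  means of regular conditional probabilities, and hence depends
  measurably on~$Z$.  Uniqueness implies that the construction commutes
  with right translations, so $(U,Z)$ is a process.
\end{proof}

\begin{prop} \label{pro:extension} Let $X$ be a self-similar process
  and let $1 \le j \le k$.  There exist an extension $(X',\rho)$ of $X$
  and continuous maps $\zeta_0, \ldots, \zeta_{j-1} \colon K' \to K$
  such that the following hold.
  \begin{enumerate}
  \item[\textup{(i)}] The law of $(\zeta_0,\ldots,\zeta_{j-1},\rho)$
    under $\mu'$ is the law of $(x_0,\ldots,x_j)$ under~$\lambda$.
  \item[\textup{(ii)}] If $\max e = l < j$ and
    $F \in L^\infty(\Phi_e)$, then
    $F \circ \zeta_l \in L^\infty(\Phi'_{e \cup \{j\}})$.
  \end{enumerate}
\end{prop}

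\begin{proof}
  Adjoin a largest element $\infty$ to~$\Q$.  The resulting ordered set
  embeds in~$\Q$, so by self-similarity we may regard $X$ as being
  indexed by $\Gamma_{\Q \cup \{\infty\}}$.  Put
  \[
  Y^c_\gamma = X_{\pi_c(\gamma) \, p_c(\infty)} \qquad \text{for
    $0 \le c \le j$ and $\gamma \in \Gamma$.}
  \]
  For $l < j$ we write $Y^{\ge l} = (Y^l,\ldots,Y^j)$ and
  $Y^{>l} = (Y^{l+1},\ldots,Y^j)$.  The family $Y^{\ge l}$ need not be
  a process, but its law has the following symmetries, where $L$ refers
  to the current value of~$l$.
  \begin{enumerate}
  \item[(Y1)] It is invariant under $R_\ell$, for $\ell \in L$.
  \item[(Y2)] The restrictions of $R_{p_j(r)}Y^{\ge l}$ and
    $Y^{\ge l}$ to $\Gamma_{<r}$ have the same law.
  \item[(Y3)] It is invariant under the automorphisms of $\Gamma$
    induced by order automorphisms of~$\Q$.
  \end{enumerate}
  Indeed, for $c \ge l$ the element $d_{lc}(\infty)$ centralises~$L$,
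  so that
  \[
  \pi_c(\gamma\ell) \, p_c(\infty) = \pi_c(\gamma) \, p_c(\infty) \cdot
  p_l(\infty)^{-1} \ell \, p_l(\infty).
  \]
  The last factor does not depend on $c$ or~$\gamma$, and (Y1)
  follows.  For $\gamma \in \Gamma_{<r}$ we have
  $\pi_c(\gamma p_j(r)) \, p_c(\infty) = \pi_c(\gamma) \,
  p_c(\{r,\infty\})$.  Hence (Y2), like (Y3), follows from
  self-similarity.

  Let $W_l$ be the smallest subset of $\Gamma$ that contains~$1$,
  satisfies $W_l L = W_l$ and contains $\gamma p_j(r)$ for all
  $r \in \Q$ and $\gamma \in W_l \cap \Gamma_{<r}$.  We have
  $W_0 \subseteq \ldots \subseteq W_{j-1}$, and these sets are
  invariant under order automorphisms of~$\Q$.  By descending induction
  on $l < j$ we construct families $Z^l$ such that, with $Z^j = X$,
  \begin{equation} \label{equ:tower}
    \begin{gathered}
      Z^{\ge l} = (Z^l,\ldots,Z^j) \text{ is a process, and} \\
      Z^{\ge l} \vert_{W_l} \text{ has the same law as } Y^{\ge l}
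      \vert_{W_l}.
    \end{gathered}
  \end{equation}

  Fix $l$ and write $W = W_l$.  We are given a process $Z = Z^{>l}$
  such that $Z \vert_W$ has the same law as $Y^{>l} \vert_W$.  For
  $l < j-1$ this holds by induction, and for $l = j-1$ it holds because
  $\pi_j$ fixes $W$ pointwise.  Let $\nu_z$ be the conditional law of
  $Y^l \vert_L$ given $Y^{>l} \vert_W = z \vert_W$.  We check the
  hypotheses of Lemma~\ref{lem:gluing}.  Hypothesis~(i) follows from
  (Y1) and $WL = W$.

  For hypothesis~(ii), let $r \in \Q$ and let $\varphi$ be a continuous
  function of finitely many coordinates from $L_{<r}$.  These
  coordinates lie in $L_{<s}$ for some $s < r$.  Let $\mathcal{Y}$ and
  $\mathcal{Y}_t$ be the $\sigma$-algebras generated by the
  restrictions of $Y^{>l}$ to $W$ and to $W \cap \Gamma_{<t}$.
  By~(Y3), the norm of $\E(\varphi(Y^l) \mid \mathcal{Y}_t)$ is the
  same for all $t > s$.  As $\mathcal{Y}_t$ increases
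  to~$\mathcal{Y}$, we obtain
  \[
  \E(\varphi(Y^l) \mid \mathcal{Y}) = \E(\varphi(Y^l) \mid
  \mathcal{Y}_r) = \kappa(Y^{>l}),
  \]
  where $\kappa$ depends only on the coordinates in
  $W \cap \Gamma_{<r}$.  By the definition of~$Y^l$, the random
  variables $\varphi(R_{p_l(r)}Y^l)$ and $\varphi(R_{p_j(r)}Y^l)$
  coincide; we denote them by~$\psi$.  From (Y1) and (Y2) we get
  \[
  \E(\psi \mid \mathcal{Y}) = \kappa(R_{p_l(r)}Y^{>l}) \qquad
  \text{and} \qquad \E(\psi \mid \mathcal{Y}') =
  \kappa(R_{p_j(r)}Y^{>l}),
  \]
  where $\mathcal{Y}' \subseteq \mathcal{Y}$ is generated by the
  coordinates in $(W \cap \Gamma_{<r}) \, p_j(r)$.  Both conditional
  expectations have the same norm as $\kappa(Y^{>l})$, so they are
  equal.  This equality involves only coordinates in~$W$.  Therefore
  $\kappa(R_{p_j(r)}Z) = \kappa(R_{p_l(r)}Z)$ almost surely.  Since $Z$
  is a process, we may replace $Z$ by $R_{p_l(r)^{-1}}Z$ and conclude
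  that $\kappa(R_{d(r)}Z) = \kappa(Z)$.  As
  $\kappa(Z) = \int \varphi \dd\nu_Z$, this proves hypothesis~(ii).

  Let $Z^l$ be the family $U$ provided by Lemma~\ref{lem:gluing}.  We
  claim that
  \begin{equation} \label{equ:collapse} Z^l_{\gamma\delta} =
    Z^l_{\pi_l(\gamma)\delta} \qquad \text{for $\gamma \in W$ and
      $\delta \in \Gamma$.}
  \end{equation}
  The set of elements $\gamma$ for which this holds for all $\delta$
  contains $1$ and is closed under right multiplication by~$L$.  If it
  contains $\gamma \in \Gamma_{<r}$, then $\pi_l(\gamma) \in L_{<r}$,
  and \eqref{equ:identify} yields
  \[
  Z^l_{\gamma p_j(r) \delta} = Z^l_{\pi_l(\gamma) d(r) p_l(r) \delta} =
  Z^l_{\pi_l(\gamma) p_l(r) \delta} = Z^l_{\pi_l(\gamma p_j(r))
    \delta}.
  \]
  This proves the claim.  The pairs $(Z^l \vert_L, Z \vert_W)$ and
  $(Y^l \vert_L, Y^{>l} \vert_W)$ have the same law, and
  $Y^l_\gamma = Y^l_{\pi_l(\gamma)}$.  Thus \eqref{equ:collapse}
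  implies~\eqref{equ:tower}.

  Finally, restrict $Z^{\ge 0}$ to $\Gamma_\N$ and let $X'$ be the
  process given by Lemma~\ref{lem:limit}.  Let
  $\zeta_0, \ldots, \zeta_{j-1}, \rho$ be the coordinate projections of
  its state space~$K^{j+1}$.  By Lemma~\ref{lem:limit}(i), this is an
  extension of~$X$.  Its marginal is the law of
  $(Y^c_1)_{c \le j} = (X_{p_c(\infty)})_{c \le j}$, which proves~(i).

  Let $e$, $l$ and $F$ be as in~(ii).  The families $Z^l \vert_L$,
  $Y^l \vert_L$ and $X \vert_L$ have the same law.  Hence, for
  every~$\alpha$, the random variable $F(Z^l_{p_a(\alpha)})$ is the
  same for all $a \in e$.  As $p_j(\alpha) \in W_l$, we see
  from~\eqref{equ:collapse} that $a = j$ also gives this variable.  By
  Lemma~\ref{lem:limit}(ii), applied to second moments,
  $F \circ \zeta_l$ is measurable with respect to
  $\Phi'_{e \cup \{j\}}$.
\end{proof}

%%%%%

\section{Multiple recurrence} \label{sec:recurrence}

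In the first three statements of this section, $X$ is a sated
self-similar process.

\begin{lemma} \label{lem:top} Let $1 \le j \le k$ and
  $J \subseteq \{0,\ldots,j-1\}$.  For $l \in J$ let
  $F_l \in L^\infty(\Phi_{e_l})$, where $\max e_l = l$.  Then, for
  $f \in L^\infty(\mu)$, the integral
  \[
  \int f(x_j) \prod\nolimits_{l \in J} F_l(x_l) \dd\lambda
  \]
  does not change if $f$ is replaced by
  $\E \big( f \mid \bigvee_{l \in J} \Phi_{e_l \cup \{j\}} \big)$.
\end{lemma}

\begin{proof}
  In the extension given by Proposition~\ref{pro:extension}, the
  integral is equal to
  $\int (f \circ \rho) \prod_l (F_l \circ \zeta_l) \dd\mu'$.  The
  product is measurable with respect to
  $\bigvee_l \Phi'_{e_l \cup \{j\}}$, and $X$ is sated.
\end{proof}

\begin{prop} \label{pro:independence} Let
  $e, J \subseteq \{0,\ldots,k\}$ be disjoint, with
  $e \ne \varnothing$.  Suppose that $f \in L^\infty(\Phi_e)$ satisfies
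  $\E \big( f \mid \bigvee_{l \in J} \Phi_{e \cup \{l\}} \big) = 0$.
  Then
  \[
  \int \widehat f \; \prod\nolimits_{l \in J} f_l(x_l) \dd\lambda = 0
  \qquad \text{for all $f_l \in L^\infty(\mu)$.}
  \]
\end{prop}

\begin{proof}
  We use induction on $\lvert J \rvert$; the case $J = \varnothing$ is
  trivial.  Let $i = \max J$ and $J' = J \smallsetminus \{i\}$.  Put
  $e^- = \{ a \in e \mid a < i \}$, and let
  \[
  e^- \cup \{i\} = b_0 \subset b_1 \subset \ldots \subset b_q = e \cup
  \{i\}
  \]
  arise by adding the remaining elements of $e$ in increasing order.
  We prove, by descending induction on~$s$, that
  \begin{equation} \label{equ:chain} \int \widehat f \, \widehat F
    \prod_{l \in J'} f_l(x_l) \dd\lambda = 0 \quad \text{for all
      $F \in L^\infty(\Phi_{b_s})$ and $f_l \in L^\infty(\mu)$.}
  \end{equation}

  For $s = q$, the function $fF \in L^\infty(\Phi_e)$ has conditional
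  expectation zero on $\bigvee_{l \in J} \Phi_{e \cup \{l\}}$, hence
  also on $\bigvee_{l \in J'} \Phi_{e \cup \{l\}}$.  Thus
  \eqref{equ:chain} follows from the proposition for~$J'$.

  Now let $s < q$, and put $m = \max b_s$ and $j = \max b_{s+1}$.  Then
  $j \in e$, and $l < m < j$ for all $l \in J'$.  For
  $F' \in L^\infty(\Phi_{b_{s+1}})$ and
  $\xi_l \in L^\infty(\Phi_{\{l,j\}})$ we evaluate all functions
  at~$x_j$ and obtain
  \[
  \int f F' \prod_{l \in J'} \xi_l \dd\mu = \int \widehat f \,
  \widehat{F'} \prod_{l \in J'} \xi_l(x_l) \dd\lambda = 0,
  \]
  by \eqref{equ:chain} for $s+1$.  Hence $f$ has conditional
  expectation zero on
  $\Phi_{b_{s+1}} \vee \bigvee_{l \in J'} \Phi_{\{l,j\}}$.  Writing
  $\widehat f = f(x_j)$ and $\widehat F = F(x_m)$, we deduce
  \eqref{equ:chain} from Lemma~\ref{lem:top}, with $e_m = b_s$ and
  $e_l = \{l\}$ for $l \in J'$.

  If $e^- = \varnothing$, then \eqref{equ:chain} for $s = 0$ is the
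  assertion.  Otherwise, put $c = \max e^-$ and write
  $\widehat f = f(x_c)$.  As $f \in L^\infty(\Phi_{e^-})$,
  Lemma~\ref{lem:top} with $j = i$ allows us to replace $f_i$ by its
  conditional expectation on
  $\Phi_{b_0} \vee \bigvee_{l \in J'} \Phi_{\{l,i\}}$.  By linearity
  and approximation in $L^2(\mu)$, we may suppose that
  $f_i = F \prod_{l \in J'} \xi_l$ with $F \in L^\infty(\Phi_{b_0})$
  and $\xi_l \in L^\infty(\Phi_{\{l,i\}})$.  Since
  $\xi_l(x_i) = \xi_l(x_l)$, the integral then has the
  form~\eqref{equ:chain} with $s = 0$.
\end{proof}

Next we need a version of the infinitary removal lemma of
Tao~\cite{Ta07} and Austin~\cite{Au10}.  We include the argument, in a
form that is adapted to Proposition~\ref{pro:independence}.

\begin{lemma} \label{lem:removal} If $B_0, \ldots, B_k \subseteq K$ are
  Borel sets with $\lambda(B_0 \times \cdots \times B_k) = 0$, then
  $\mu(B_0 \cap \ldots \cap B_k) = 0$.
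\end{lemma}

\begin{proof}
  For $1 \le s \le k+1$ put
  $\Lambda_i^s = \bigvee \{ \Phi_e \mid i \in e, \, \lvert e \rvert = s
  \}$.  We prove the assertion for sets $B_i \in \Lambda_i^s$, by
  descending induction on~$s$.  The case $s = 1$ is the lemma.  For
  $s = k+1$ the two measures in question are equal.

  Let $s \le k$.  For the rest of the proof, $e$ runs through the sets
  of size~$s$.  Put
  \[
  \Phi_e^+ = \bigvee\nolimits_{l \notin e} \Phi_{e \cup \{l\}} \qquad
  \text{and} \qquad \Psi = \bigvee\nolimits_{\lvert b \rvert = s+1}
  \widehat\Phi_b .
  \]
  The $\sigma$-algebras $\Psi$ and $\widehat\Phi_{e'}$, for
  $e' \ne e$ of size~$s$, are contained in the one generated by the
  coordinates $x_l$ with $l \notin e$.  Let $\psi \in L^\infty(\Psi)$
  and $F_e \in L^\infty(\Phi_e)$, and put
  $F_e^+ = \E(F_e \mid \Phi_e^+)$.  Applying
  Proposition~\ref{pro:independence} to one set $e$ at a time, we obtain
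  \begin{equation} \label{equ:cond-indep} \int \psi \prod\nolimits_e
    \widehat{F_e} \dd\lambda = \int \psi \prod\nolimits_e
    \widehat{F_e^+} \dd\lambda .
  \end{equation}
  Thus the $\widehat\Phi_e$ are conditionally independent given~$\Psi$,
  and $\E(\widehat{F_e} \mid \Psi) = \widehat{F_e^+}$.

  Choose finite subalgebras $\mathcal{G}_e \subseteq \Phi_e$, and put
  \[
  \Lambda_i = \Lambda_i^{s+1} \vee \bigvee\nolimits_{e \ni i}
  \mathcal{G}_e \qquad \text{and} \qquad \Sigma = \Psi \vee
  \bigvee\nolimits_e \widehat{\mathcal{G}}_e .
  \]
  We claim that
  \begin{equation} \label{equ:local} \E(F(x_i) \mid \Sigma) = \E(F \mid
    \Lambda_i)(x_i) \qquad \text{for $F \in L^\infty(\Lambda_i^s)$.}
  \end{equation}
  It suffices to consider $F = \prod_{e \ni i} F_e$ and to show that
  the left-hand side is a $\Lambda_i$-measurable function of~$x_i$.  By
  conditional independence, the left-hand side is
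  $\prod_{e \ni i} \E(\widehat{F_e} \mid \Psi \vee
  \widehat{\mathcal{G}}_e)$.  On an atom $D$ of~$\mathcal{G}_e$, the
  factor with index $e$ is the value at $x_i$ of
  $\E(F_e 1_D \mid \Phi_e^+) / \E(1_D \mid \Phi_e^+)$.  As
  $\Phi_e^+ \subseteq \Lambda_i^{s+1}$, the claim follows.

  Let $B_i \in \Lambda_i^s$ satisfy $\lambda(\prod_i B_i) = 0$, and put
  \[
  C_i = \big\{ \E(1_{B_i} \mid \Lambda_i) > 1 - \tfrac{1}{k+2} \big\}
  \qquad \text{and} \qquad C = C_0 \times \cdots \times C_k \in \Sigma .
  \]
  By~\eqref{equ:local}, we have
  $\lambda(C \cap \{ x_i \notin B_i \}) \le \lambda(C)/(k+2)$ for
  each~$i$.  These $k+1$ sets cover $C$ up to a null set, so
  $\lambda(C) = 0$.

  Fix an atom $D_e$ of each~$\mathcal{G}_e$.  On
  $\bigcap_{e \ni i} D_e$, the set $C_i$ agrees with a set
  $C_i' \in \Lambda_i^{s+1}$.  The set
  $D_e' = \{ \E(1_{D_e} \mid \Phi_e^+) > 0 \}$ contains $D_e$ up to a
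  null set.  From $\lambda(C) = 0$ and~\eqref{equ:cond-indep} we deduce
  that the Cartesian product of the sets
  $C_i' \cap \bigcap_{e \ni i} D_e' \in \Lambda_i^{s+1}$ is
  $\lambda$-null.  By induction, their intersection is $\mu$-null, and
  hence so is $\bigcap_i C_i \cap \bigcap_e D_e$.  Summing over the
  choices of atoms gives $\mu(\bigcap_i C_i) = 0$.

  Finally, let each $\mathcal{G}_e$ increase to~$\Phi_e$.  Then
  $\Lambda_i$ increases to~$\Lambda_i^s$, and
  $\mu(C_i \mathbin{\triangle} B_i) \to 0$ by martingale convergence.
  Therefore $\mu(\bigcap_i B_i) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:recurrence}}]
  Suppose that the theorem fails for $k$ and~$\delta$.  For each $N$
  choose a counterexample with $c = 1/N$, and put
  $P_a(r) = \mathrm{id}$ for $r > N$.  For $a < b$ write
  $D(\alpha) = P_b(\alpha)P_a(\alpha)^{-1}$.  If $r < s$, then
  \[
  D(r) D(s) = D(\{r,s\}) = D(r) \, P_a(r) D(s) P_a(r)^{-1},
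  \]
  so $P_a(r)$ commutes with~$D(s)$.  Hence $p_a(r) \mapsto P_a(r)$
  defines an action of $\Gamma_\N$ on~$\Omega$, and
  $X_\gamma(\omega) = 1_A(\gamma\omega)$ defines an $\N$-process with
  state space $\{0,1\}$.

  A weak limit point of the laws of these processes, for
  $N \to \infty$, is an $\N$-process with $\mu(\{1\}) \ge \delta$ and
  $\E \prod_{a=0}^k X_{p_a(\alpha)} = 0$ for all~$\alpha$.  By
  Lemmas~\ref{lem:limit} and~\ref{lem:sated}, there are a sated
  self-similar process and a Borel set $B$ in its state space such that
  $\mu(B) \ge \delta$ and $\lambda(B^{k+1}) = 0$.  This contradicts
  Lemma~\ref{lem:removal}.
\end{proof}

%%%%%

\section{Eventually amenable groups} \label{sec:groups}

An eventually amenable group need not carry an invariant mean.  But
the number $N$ in Theorem~\ref{thm:recurrence} is known in advance, so
it is enough to find a mean that is invariant under $N$ suitably
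chosen elements.

\begin{proof}[Proof of Theorem~{\rm\ref{thm:eventually}}]
  Choose a finite set $E \subseteq G$ such that, for $F = E^k$, the set
  $F^{-1}A$ contains a right translate of every finite subset
  of~$G^k$.  Let $N$ be given by Theorem~\ref{thm:recurrence} for $k$
  and $\delta = 1/\lvert F \rvert$.  Let $G_0 \le G$ be a subgroup of
  finite index in which any $N \lvert E \rvert$ elements generate an
  amenable group.  Passing to the core, we may suppose that $G_0$ is
  normal.  We put $M = N \, \lvert G : G_0 \rvert$.

  Let $g(1), \ldots, g(M) \in G$.  Every interval of length
  $\lvert G : G_0 \rvert$ contains a non-empty subinterval $\beta$ with
  $g(\beta) \in G_0$, because two of the partial products, including
  the empty one, agree modulo~$G_0$.  Thus there are
  $\beta_1 < \ldots < \beta_N$ such that $h(r) = g(\beta_r) \in G_0$
  for all~$r$.  Since $G_0$ is normal, the group
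  \[
  H = \langle y^{-1} h(r) \, y \mid y \in E, \; 1 \le r \le N \rangle
  \]
  is amenable.

  Let $(S_n)$ be a left F{\o}lner sequence in~$H^k$, and choose
  $z_n \in G^k$ such that $S_n z_n \subseteq F^{-1}A$.  A limit point
  of the uniform distributions on the sets $S_n z_n$ is a mean $m$ on
  $G^k$ that is invariant under left multiplication by $H^k$ and
  satisfies $m(F^{-1}A) = 1$.  Choose $f \in F$ with
  $m(f^{-1}A) \ge \delta$, and put $m'(B) = m(f^{-1}B)$ for
  $B \subseteq G^k$.  Then $m'(A) \ge \delta$, and $m'$ is invariant
  under $f H^k f^{-1}$.  By the definition of~$H$, this group contains
  $\langle h(1), \ldots, h(N) \rangle^k$.

  We regard $m'$ as a Radon probability measure on the Stone--\v{C}ech
  compactification of~$G^k$.  Let $P_j(\alpha)$ be the transformation
  induced by multiplying the first $j$ coordinates from the left
  by~$h(\alpha)$.  For $a < b$, the quotient
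  $P_b(\alpha)P_a(\alpha)^{-1}$ multiplies the coordinates
  $a+1, \ldots, b$ by $h(\alpha)$, so the hypotheses of
  Theorem~\ref{thm:recurrence} are satisfied.  Applying the theorem to
  the closure of~$A$, we find $\alpha$ such that the set
  $\bigcap_{j=0}^k P_j(\alpha)^{-1}A \subseteq G^k$ has positive mean.
  In particular, this set is non-empty, and $A$ contains a corner with
  step $h(\alpha) = g(\bigcup_{r \in \alpha} \beta_r)$.
\end{proof}

It remains to construct eventually amenable groups that are not
amenable.  Let $p$ be a prime and let $\mathcal{F}$ be a free pro-$p$
group of finite rank~$n$.  Its Zassenhaus filtration consists of open
normal subgroups $D_1 \supseteq D_2 \supseteq \ldots$ with trivial
intersection such that $[D_i,D_j] \subseteq D_{i+j}$ and
$D_i^{\, p} \subseteq D_{pi}$.  For $1 \ne w \in \mathcal{F}$, let
$\deg w$ be the largest $i$ with $w \in D_i$.  A finitely generated
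group is a \emph{Golod--Shafarevich group} if, for some prime~$p$, its
pro-$p$ completion is the quotient of such a group $\mathcal{F}$ by a
set $R$ of relators satisfying
\begin{equation} \label{equ:GS} 1 - n\tau + \sum\nolimits_{w \in R}
  \tau^{\deg w} < 0 \qquad \text{for some $\tau \in (0,1)$.}
\end{equation}
The set $R$ may be infinite.  For instance, the free group of rank $2$
is a Golod--Shafarevich group.

\begin{thm}[Ershov~\cite{Er11}] \label{thm:ershov} Every
  Golod--Shafarevich group has an infinite quotient with Kazhdan's
  property~\textup{(T)}.
\end{thm}

\begin{lemma} \label{lem:golod} Every Golod--Shafarevich group $\Delta$
  has a Golod--Shafarevich quotient that contains, for every
  $d \in \N$, a subgroup of finite index all of whose $d$-generator
  subgroups are finite.
\end{lemma}

\begin{proof}
  Choose $p$, $\mathcal{F}$, $R$ and $\tau$ as above, and let
  $-\varepsilon$ be the left-hand side of~\eqref{equ:GS}.  For each $d$
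  choose $n_d$ such that $d \tau^{n_d} \le 1/2$.  Let $\Delta_d$
  consist of the elements of $\Delta$ whose images in the pro-$p$
  completion lift to~$D_{n_d}$.  This is a subgroup of finite index
  in~$\Delta$.

  Enumerate the tuples in $\bigcup_d (\Delta_d)^d$ as
  $t_1, t_2, \ldots$, and choose $m_1, m_2, \ldots \in \N$ such that
  $\sum_i 2^{1-m_i} < \varepsilon$.  For each~$i$, we impose as
  relators on $\Delta$ all left-normed commutators of length $m_i$ in
  the entries of~$t_i$, as well as the $p^{m_i}$th powers of these
  entries.  In the resulting quotient $\overline\Delta$, the entries of
  $t_i$ generate a nilpotent group and have finite order; so they
  generate a finite group.  Thus all $d$-generator subgroups of the
  image of $\Delta_d$ are finite.

  A presentation for the pro-$p$ completion of $\overline\Delta$ is
  obtained by adding the same words to~$R$, evaluated at lifts of the
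  entries to~$D_{n_d}$, where $d$ is the length of the tuple.  The
  non-trivial new relators belonging to $t_i$ have degree at least
  $m_i n_d$.  Hence they increase the sum in~\eqref{equ:GS} by at most
  \[
  (d^{m_i} + d) \, \tau^{m_i n_d} \le 2 \, (d\tau^{n_d})^{m_i} \le
  2^{1-m_i}.
  \]
  By the choice of the~$m_i$, the inequality~\eqref{equ:GS} remains
  valid.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:kazhdan}}]
  Let $\Delta$ be a Golod--Shafarevich group, and let
  $\overline\Delta$ be the quotient provided by Lemma~\ref{lem:golod}.
  By Theorem~\ref{thm:ershov}, the group $\overline\Delta$ has an
  infinite quotient $G$ with property~(T).  Eventual amenability passes
  to quotients, so Theorem~\ref{thm:eventually} applies to~$G$.  In
  particular, $G$ has the IP van der Waerden property.  An infinite
  group with property~(T) is not amenable, and the last assertion
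  follows on taking $\Delta$ to be free of rank~$2$.
\end{proof}

%%%%%

\end{document}
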